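\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand\bC{\mathbb{C}}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\PU{\mathbf{PU}(2,1)}
\newcommand\Fr{\mathrm{Fr}}
\newcommand\dev{\mathrm{dev}}
\newcommand\cO{\mathcal{O}}
\newcommand\cK{\mathcal{K}}

\begin{document}

\title[Spherical CR structures with dense holonomy]{Spherical CR structures with prescribed dense holonomy.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented 3-manifold. We prove that a representation of $\pi_1(M)$ into $\PU$ with dense image is the holonomy of an unbranched spherical CR structure on $M$ if and only if it lifts to the double cover of $\PU$. The same statement holds for flat conformal structures. This is a three dimensional analogue of the theorem of Gallo, Kapovich and Marden. As a consequence, all but finitely many Dehn fillings of the figure eight knot complement carry spherical CR structures, and so does every closed oriented 3-manifold whose fundamental group maps onto a free group of rank two.
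\end{abstract}

\maketitle

\section{Introduction}

A spherical CR structure on a 3-manifold $M$ is an atlas with values in the boundary $S^3$ of the complex ball and with transition maps in $\PU$ (see \cite{BS,S}). It determines a holonomy representation of $\pi_1(M)$. Representations can be found by solving polynomial equations, while structures are much harder to construct. One would therefore like to know which representations are holonomies.

For the figure eight knot complement, Falbel \cite{F} computed representations with unipotent boundary holonomy. One of them was realized by a branched structure by Falbel and Wang \cite{FW} and by a complete structure by Deraux and Falbel \cite{DF}. Falbel and Wang ask for a general method leading from a representation to a structure, and they propose branched structures as an intermediate step. The known structures on closed hyperbolic manifolds come from particular discrete groups and their deformations (see \cite{S,A}, and \cite{MX} for a recent account). General existence results change the manifold: one removes a point \cite{J}, or takes a connected sum with an auxiliary manifold, as in the work of Hwang and Kapovich (see \cite{K}). In the other direction, Goldman \cite{G1} showed that closed Euclidean and Sol manifolds have no spherical CR structure.

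In this paper we solve the problem for representations with dense image, that is, for those which are Zariski dense and not discrete. \emph{Such a representation of the fundamental group of a closed oriented 3-manifold is the holonomy of a spherical CR structure on that manifold if and only if it lifts to the double cover of $\PU$.} This is Theorem \ref{main} in section \ref{sec:main}. The criterion is parallel to the one of Gallo, Kapovich and Marden \cite{GKM} for complex projective structures on surfaces, where a non-elementary representation has to lift to $\mathbf{SL}(2,\bC)$. We also prove a relative version (Theorem \ref{relative}) and the same results for flat conformal structures (Theorem \ref{conformal}). Some hypothesis on the image is needed, since a closed manifold whose holonomy is relatively compact is covered by $S^3$. Our method says nothing about discrete representations.

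Acosta \cite{A} constructed spherical CR structures on the Dehn fillings of the figure eight knot complement whose slopes lie in a small interval with endpoint $-3$. We obtain them for all but finitely many slopes and for both orientations (Corollary \ref{fillings}). We also obtain a structure on $M$ whenever $\pi_1(M)$ maps onto a free group of rank two (Corollary \ref{free}).

The proof does go through branched structures. It is easy to make the branch locus a single arc, but there is no control on its length or shape. We construct a finite family of unbranched cobordisms from a surface to itself, called a stack. They can be piled up in any order on a handlebody without changing its topology, and a suitable pile can be substituted for a thin neighborhood of an arbitrary branch arc. The holonomy of a stack factors through a free group, so it can be perturbed into any dense subgroup, and the handlebody can then be placed inside $M$. Placing it there creates more branching, which only makes the arc longer. The cobordisms are themselves first constructed with branch curves. These are removed by gluing in circle bundles. The bundles have branch curves of their own, but those are independent of the genus of the base, and a base of large genus has room to remove them too.

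Several ingredients come from earlier work. Replacing a neighborhood of a branch locus by a piece built from a discrete group is the method of \cite{K}. Circle bundles which follow a given curve appear in \cite{GLT}, and real and complex Fuchsian pieces are combined in \cite{GKL}. Bubbling comes from \cite{GKM}, and Lemma \ref{join} is a variant of a move of Montesinos \cite{Mo}. The plan of absorbing all defects into one fixed object is modeled on $h$-principles such as \cite{BEM}.

\section{The sphere and its geometric structures.}

All 3-manifolds are oriented. We write $G=\PU$ and refer to \cite{G2} for complex hyperbolic geometry. As $G$ retracts onto $\mathbf U(2)$, it has a unique connected double cover $\tilde G$.

\subsection{Heisenberg coordinates.}
We identify $S^3=\partial\mathbf H^2_\bC$ with $\mathfrak N\cup\{\infty\}$, where $\mathfrak N=\bC\times\bR$ is the Heisenberg group. Let $\tau_s=\exp(s\xi)\in G$ be the left translation by $(s,0)$, $s\in\bR$, and let $\delta_r(z,t)=(rz,r^2t)$. The real axis together with $\infty$ bounds a totally real plane in $\mathbf H^2_\bC$, and the vertical axis together with $\infty$ bounds a complex geodesic. Orthogonal projection makes the complement in $S^3$ of either circle an equivariant circle bundle over the corresponding plane.

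\subsection{CR structures.}
A representation $\rho:\pi_1(W)\to G$ defines a flat $S^3$-bundle $E\to W$. A spherical CR structure with holonomy $\rho$, or simply a \emph{structure}, is a section of $E$ which is an orientation preserving local homeomorphism in flat trivializations. It induces a smooth structure. Homeomorphisms of 3-manifolds are isotopic to diffeomorphisms, so we may cut and paste by homeomorphisms and ignore corners.

A structure on a manifold with boundary is understood to extend slightly beyond the boundary. The \emph{germ} along a compact subset is the structure on an unspecified neighborhood of it. Two manifolds can be glued along boundary surfaces with isomorphic germs if they lie on opposite sides.

We use the Ehresmann--Thurston \emph{deformation principle} in the following form. Over a compact manifold, a section defining a structure still defines one after a small perturbation of the flat connection, and it may also be replaced near a closed subset by any sufficiently $C^1$-close section.

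\subsection{Formal structures.}
A \emph{formal structure} consists of a flat bundle $E$, a section $s$, and an orientation preserving isomorphism $TW\to s^*T^vE$, where $T^vE$ is the vertical tangent bundle. It is \emph{genuine} where the isomorphism is the derivative of $s$. For fixed $E$, formal structures are the sections of a bundle whose fiber is the oriented frame bundle $\Fr\simeq S^3\times\mathbf{SO}(3)$ of $S^3$. This fiber is connected, with $\pi_1=\bZ/2$ and $\pi_2=0$. This gives the first two of the following facts.

\begin{itemize}
\item[(F1)] Two formal structures with the same flat bundle on a 1-handle, equal at its feet, are homotopic relative to the feet, possibly after composing one with a full twist of the handle. Two formal structures along a 2-disc, equal along its boundary, are homotopic relative to it. A formal structure along a 2-sphere extends over a ball.
\item[(F2)] Call a framed knot \emph{null} if the formal structure extends over a 2-handle attached along it. This means that the holonomy is trivial and that the frame given by the tangent and the framing develops to the nontrivial class in $\pi_1(\Fr)$. For a knot with trivial holonomy, exactly one of two consecutive framings is null.
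\item[(F3)] A formal structure which is genuine near a subcomplex $A$ can be made genuine near any further subcomplex of dimension at most two, by a homotopy fixed near $A$.
\end{itemize}
Fact (F3) is the relative Smale--Hirsch immersion theorem, applied to one cell at a time (see \cite{EM2}). A curve in a surface is always framed by the surface.

\begin{lem}\label{lift}
A representation $\rho:\pi_1(W)\to G$ underlies a formal structure if and only if it lifts to $\tilde G$.
\end{lem}

\begin{proof}
The lifts of elements of $G$ to the universal cover of $\Fr$ form a double cover of $G$. It is $\tilde G$, because the rotations about the vertical axis trace the nontrivial loop of $\Fr$. Hence $\rho$ lifts exactly when $T^vE$ is spin. The fiber of $E$ is 2-connected, so $E$ has a section $s$, and $T^vE$ is spin exactly when $s^*T^vE$ is. An oriented bundle of rank three over $W$ is spin if and only if it is trivial, and $TW$ is trivial.
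\end{proof}

\subsection{Branched structures.}
In this paper a \emph{branched structure} is locally modeled either on $S^3$ or on the threefold cyclic cover of a ball in $S^3$ branched along a smooth arc. Unlike in \cite{FW}, the arc is arbitrary and the order is always three. A meridian of the branch locus covers a null curve three times, so it is null. A branched structure therefore gives a formal structure which is genuine outside a thin neighborhood of the branch locus.

A component of the branch locus is a \emph{standard circle} if it is null-homotopic and its germ is that of the branch curve in the threefold cyclic cover of $S^3$ branched over an unknot. A \emph{connecting arc} is an embedded arc which meets the branch locus exactly at its ends, and whose development is smooth, embedded, and not tangent there to the developed branch curves. The next three lemmas are proved in the Appendix.

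\begin{lem}\label{wrinkle}
Let $W$ be compact, with a formal structure which is genuine near $\partial W$. Then $W$ has a branched structure, with the same flat bundle and the same germ along $\partial W$, whose branch locus is a finite union of standard circles.
\end{lem}

\begin{lem}\label{join}
A connecting arc has arbitrarily small ball neighborhoods, meeting the branch locus in two arcs, with the following property. The structure can be changed in the interior of the ball so that its branch locus consists of two arcs, each going from an end of the first old arc to an end of the second.
\end{lem}

We call this operation \emph{joining}. It merges a closed component of the branch locus with any other component.

\begin{lem}\label{common}
Let $W$ be compact, possibly disconnected, with a branched structure whose branch locus consists of standard circles and properly embedded arcs $k_1,\dots,k_r$. Suppose that each component of $W$ contains one of the arcs, and that isomorphisms from the germ along $k_1$ to the germs along the $k_i$ are given. After finitely many changes inside balls, the branch locus consists only of arcs $k_1',\dots,k_r'$. Each $k_i'$ is homotopic to $k_i$ with fixed ends, and the germs along the $k_i'$ are isomorphic by maps which agree with the given ones near the ends.
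\end{lem}

\section{The figure eight knot.}

This section supplies representations to which the main theorem applies. It is not used in the proof of that theorem.

\begin{pro}\label{eight}
For all but finitely many Dehn fillings $M$ of the figure eight knot complement, there is a representation $\pi_1(M)\to G$ with dense image which lifts to $\tilde G$.
\end{pro}

\begin{proof}
The knot group is $\langle a,b,t\mid tat^{-1}=aba,\ tbt^{-1}=ab\rangle$, with meridian $t$ and longitude $\ell=a^{-1}b^{-1}ab$ (see \cite{FW}). We use the triangle group quotient found in \cite{DF}. Let $I_1,I_2,I_3$ be involutions with $(I_1I_2)^3=(I_1I_3)^3=(I_2I_3)^4=1$, and write $ij\cdots$ for $I_iI_j\cdots$. Put
$$
a=23,\qquad b=23213212,\qquad t=3212.
$$
Then $tat^{-1}=32132123=aba$, $tbt^{-1}=321321=ab$ and $\ell=t^3$. The elements $a$ and $t$ generate the subgroup of even words.

Take for $I_k$ the complex reflections with unit polar vectors $n_k$ such that
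$$
|\langle n_1,n_2\rangle|=|\langle n_1,n_3\rangle|=\tfrac12,\qquad
\langle n_1,n_2\rangle\langle n_2,n_3\rangle\langle n_3,n_1\rangle=\frac{e^{i\psi}}{4\sqrt2},
$$
where $-\sqrt2/4<\cos\psi<0$. The Gram determinant is $\cos\psi/(2\sqrt2)$, so the signature is $(2,1)$. The mirrors of $I_3$ and $I_2I_1I_2$ meet at an angle $\theta$ with
$$
\cos^2\theta=\frac34-\frac{\cos\psi}{\sqrt2}.
$$
Thus $\theta$ takes every value in $(0,\pi/6)$, and $t$ is conjugate to $\mathrm{diag}(e^{2i\theta},e^{-2i\theta})\in\mathbf{SU}(2)$.

The group generated by the $I_k$ is irreducible. It preserves no real plane, since the triple product is not real. It is therefore discrete or dense \cite{CG}, and it is dense when $\theta/\pi$ is irrational. Generating a dense subgroup of a simple Lie group is an open condition \cite{BG}. So the even subgroup is dense for all $\theta$ in some interval $J$.

Lift a complex reflection $I$ to $\tilde I\in\tilde G$ along the path of positive rotations about its mirror. Then $\tilde I^2$ is the nontrivial central element. If the mirrors of $I$ and $I'$ meet, $\tilde I\tilde I'^{-1}$ lies in a subgroup of $\tilde G$ which projects isomorphically to a conjugate of $\mathbf{SU}(2)$, so it has the same order as $II'$. Hence $I_jI_k\mapsto\tilde I_j\tilde I_k^{-1}$ lifts the representation of the abstract even subgroup. It sends $t$ to $\tilde I_3(\tilde I_2\tilde I_1\tilde I_2^{-1})^{-1}$, which has the same order as $t$.

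The lifted representation thus descends to the filling of slope $p/q$ when $(p+3q)\theta\in\pi\bZ$. The knot is amphichiral, so we may assume $pq\ge0$. For all but finitely many such slopes, $|p+3q|$ is large enough for a solution $\theta\in J$ to exist.
\end{proof}

\section{Tubes}

\subsection{Tubes and walls.}
In the real plane consider the horocycle centered at $\infty$ along which $\tau_1$ translates by length one. Its preimage in $S^3$ is a $\tau$-invariant cylinder around the real axis. This cylinder meets the plane $\{\mathrm{Re}\,z=0\}$ in the boundary of a disc $\Delta$ containing the origin. The discs $\delta_r\Delta$ are nested, and the outside of the cylinder lies over the horodisc.

Fix a norm on the Lie algebra of $G$. A path $h:J\to G$ is \emph{$\eta$-straight} if $|h^{-1}h'-\xi|\le\eta$, and \emph{straight} if $h^{-1}h'=\xi$. For small $\eta$ the map
$$
\Psi_h:\delta_2\Delta\times J\to S^3,\qquad \Psi_h(x,s)=h(s)x,
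$$
is a local diffeomorphism. The resulting structure on $\delta_2\Delta\times J$ is the \emph{tube} of $h$, and $\{0\}\times J$ is its \emph{axis}.

Fix a smooth function $\chi:[0,1]\to[0,1]$ equal to $0$ on $[0,1/3]$ and to $1$ on $[2/3,1]$. For $g$ near $\tau_1$ let
$$
h_g(s)=\exp\big(\chi(s)\log(g\tau_{-1})\big)\,\tau_s,\qquad 0\le s\le1 .
$$
This path goes from $1$ to $g$ and is straight near both ends. Paths will be concatenated after left translation.

\begin{defn}
The \emph{wall} $A(g_1,\dots,g_n)$ is the germ along $\partial\Delta\times[0,n]$ of the tube of the concatenation of $h_{g_1},\dots,h_{g_n}$. Its \emph{inner side} is the side of the axis. If $g_1\cdots g_n=1$, we may identify the two ends and obtain a \emph{closed wall}, which is a torus with trivial holonomy.
\end{defn}

\begin{lem}\label{shadow}
There are $\eta_0>0$ and a neighborhood $\cO_0$ of $1$ in $G$ with the following property. Let $h$ be an $\eta_0$-straight path on $J=[0,n]$ or $J=\bR/n\bZ$, and choose $e_k\in\cO_0$ for each integer point $k\in J$. If $J=[0,n]$, assume that $h$ is straight on $[0,1]$ and $[n-1,n]$, and that $e_0=e_n=1$. Put
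$$
g_k=e_{k-1}^{-1}\,h(k-1)^{-1}h(k)\,e_k .
$$
Then the wall, or closed wall, $A(g_1,\dots,g_n)$ embeds in the tube of $h$ and bounds a tubular neighborhood of the axis on its inner side. If $J=[0,n]$, the embedding is the inclusion over $[0,1/3]$ and $[n-1/3,n]$.
\end{lem}

\begin{proof}
Let $\hat h$ be the concatenation of the $h_{g_k}$, with $\hat h(k)=h(k)e_k$. On any interval of bounded length, after one left translation, $h$ and $\hat h$ are both $C^1$-close to $\tau$. So the locally defined map $\Psi_h^{-1}\Psi_{\hat h}$ on $\Delta\times J$ is $C^1$-close to the inclusion, uniformly in $n$. It is therefore an embedding onto a tubular neighborhood of the axis.
\end{proof}

\subsection{Tubes around Legendrian curves.}

\begin{lem}\label{thin}
Let $\eta>0$ be small, and let $W$ have a structure.
\begin{enumerate}
\item A Legendrian knot in $W$ with trivial holonomy is, for all large $n$, the axis of an embedded tube of an $\eta$-straight path on $\bR/n\bZ$. These tubes shrink to the knot as $n\to\infty$.
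\item There is $L$, depending only on $\eta$, with the following property. Suppose that a Legendrian arc begins and ends with the axes of two disjoint embedded straight tubes of length $L$, which it does not meet otherwise. Then it is the axis of an embedded tube of an $\eta$-straight path on some $[0,n]$, which agrees with the given tubes over $[0,1]$ and $[n-1,n]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c(\sigma)$ be the developed curve. The group $G$ is transitive on nonzero vectors in the contact planes, with connected stabilizer. So there is a path $u(\sigma)$ in $G$ which takes the origin to $c(\sigma)$ and the unit vector of the real axis to $c'(\sigma)$. We choose it periodic in case (1), and equal to the given straight paths in case (2). Then $u^{-1}u'-\xi$ lies in the Lie algebra $\mathfrak p$ of the stabilizer of the origin.

Put $h=u(\sigma)\delta_{r(\sigma)}$, where $0<r\le1$, and use the parameter $s$ given by $d\sigma=r\,ds$. We have $\mathrm{Ad}(\delta_r^{-1})\xi=\xi/r$, and $\mathrm{Ad}(\delta_r^{-1})$ is bounded on $\mathfrak p$. Hence
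$$
\Big|h^{-1}\frac{dh}{ds}-\xi\Big|\le \mathrm{const}\cdot\Big(r\,|u^{-1}u'-\xi|+\Big|\frac{dr}{d\sigma}\Big|\Big).
$$
In case (1) take $r$ to be a small constant. In case (2) the first term vanishes along the given tubes. If $L$ is large, $r$ can decrease slowly along them from $1$ to an arbitrarily small value, which we keep on the rest of the arc. Varying this value makes the total length an integer. In both cases the tube is embedded, because $(x,\sigma)\mapsto u(\sigma)x$ parametrizes a tubular neighborhood of the curve for small $x$.
\end{proof}

A neighborhood of a branch curve is the threefold cyclic cover of an unbranched solid torus or cylinder, branched over its core. A small isotopy makes the core Legendrian, relative to any end portions which are already Legendrian \cite[\S3.3]{Ge}. Composing the covering map with the ambient isotopy changes the structure only near the curve. We refer to this as \emph{making the branch curve Legendrian}. Lemmas \ref{shadow} and \ref{thin} can then be applied in the quotient.

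\section{Circle bundles}

The aim of this section is to fill any finite collection of closed walls by one product of a surface and a circle, whose remaining boundary does not depend on the walls.

\subsection{Blocks.}
For $\kappa>1$ write $(\mathfrak N-\{0\})/\langle\delta_\kappa\rangle=S^2\times S^1$, the circles being the orbits of the dilations. The halves of the real and vertical axes give four points of $S^2$.

Consider a torsion free Fuchsian group acting on the real plane or on the complex geodesic. Suppose that $\delta_\kappa$ is the holonomy of a nonseparating simple closed geodesic $\beta$ of the quotient surface. The circle bundle over this surface has a structure. Its part over the standard collar of $\beta$ is
$$
(S^2-D_1-D_2)\times S^1,
$$
where $D_1,D_2$ are discs around the two corresponding points. As $\kappa\to1$, the width of the collar tends to infinity and the discs shrink. We fix $\kappa$ so that the two real discs and the two complex discs are pairwise disjoint.

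Removing the part over the collar leaves two boundary tori $\partial D_i\times S^1$, which we call \emph{ends}. The orbits of the dilations are preferred sections over them. A \emph{block} is a circle bundle over a compact connected orientable surface, with a structure which has trivial holonomy on the fibers, and with two such ends. Ends of two blocks corresponding to different discs $D,D'$ can be connected by $(S^2-D-D')\times S^1$. This piece is a circle bundle over an annulus, over which the preferred sections extend. So blocks can be assembled in a chain, and their Euler numbers relative to the preferred sections add up.

A closed surface of genus two gives a real block. It also gives a complex block: lift its group to $\mathbf{SU}(1,1)$ with positive trace on $\beta$. With the orientation coming from $S^3$, the Euler number is the self-intersection of the surface in the quotient of $\mathbf H^2_\bC$. The real surface is Lagrangian, and the square of the normal bundle of the complex one is its tangent bundle. The Euler numbers are therefore $2$ and $-1$.

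\subsection{Filling walls.}

\begin{lem}\label{fill}
There is a neighborhood $\mathcal U$ of $\tau_1$ with the following property. Let $A(g_1,\dots,g_n)$ be a closed wall with $n$ odd and all $g_k\in\mathcal U$. Then there is a block whose boundary consists of its two ends and this wall. The block lies on the inner side of the wall, and the circles $\partial\Delta\times\{s\}$ are fibers.
\end{lem}

\begin{proof}
Take a real Fuchsian surface of genus three with one cusp and with a geodesic $\beta$ as above. Cut off the cusp along the horocycle of length one, which misses the collar of $\beta$, and call the result $P$. The circle bundle over $P$ has boundary $\partial\Delta\times\bR/\bZ$, with the germ of the straight wall, and lies on its inner side. After an isotopy of the fibration, the circles $\partial\Delta\times\{s\}$ are fibers. Write $P$ as a boundary connected sum of one-holed tori $T,T',T''$, where $T\cap\partial P=[1/4,3/4]$ and $T'$ contains the collar.

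Replace the germ over $T\cap\partial P$ by that of $A(g)$, keeping the germ over the other arc of $\partial T$. For $g$ near $\tau_1$ this changes the holonomy of $\partial T$ slightly. The holonomy of $T$ is Zariski dense in $\mathbf{SO}(2,1)$, so its centralizer in the Lie algebra of $G$ is zero. The commutator map $G\times G\to G$ is therefore a submersion at this point \cite{G3}, and the new flat bundle on the boundary extends to one over $T$ which is close to the old one. By the deformation principle the new germ extends over $T\times S^1$, for all $g$ in some neighborhood $\mathcal U$.

Now take the $n$-sheeted cover of $P$ which is trivial over $T$ and $T'$, and in which the generators of $\pi_1(T'')$ act on $\bZ/n$ by $x\mapsto x+1$ and $x\mapsto-x$. Their commutator is an $n$-cycle, so the boundary of the cover is one circle $\bR/n\bZ$. Each unit interval of this circle is adjacent to its own copy of $T$. Deform the bundle over the $k$-th copy using $g_k$, and remove the part over one lift of the collar.
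\end{proof}

We call such closed walls \emph{fine}. By Lemmas \ref{shadow} and \ref{thin}, a Legendrian knot with trivial holonomy has arbitrarily thin tubular neighborhoods bounded by fine walls.

\begin{pro}\label{product}
Let $A_1,\dots,A_r$ be fine walls, and let $\sigma_i\subset A_i$ be a section of the fibration by the circles $\partial\Delta\times\{s\}$. There are a compact connected oriented surface $S$, with boundary circles $b_1,b_2,s_1,\dots,s_r$, and a structure on $S\times\bR/\bZ$ such that:
\begin{enumerate}
\item the holonomy of the circle factor is trivial;
\item $s_i\times\bR/\bZ$ is the fibered wall $A_i$, the manifold lies on its inner side, and $s_i\times\{0\}=\sigma_i$;
\item the parametrized germs along $b_1\times\bR/\bZ$ and $b_2\times\bR/\bZ$ do not depend on $r$, the $A_i$ or the $\sigma_i$.
\end{enumerate}
\end{pro}

\begin{proof}
Form a chain of the blocks given by Lemma \ref{fill}, with a fixed real block of genus two at each extremity. It has an integer Euler number relative to the $\sigma_i$ and to the preferred sections at the two free ends. Insert blocks of Euler numbers $2$ and $-1$ in the middle until this number is zero. The boundary sections then extend to a global section, which gives the product decomposition.
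\end{proof}

\section{Stacks}

\subsection{Definition.}
Let $H$ be a handlebody, $D\subset\partial H$ a disc, and $F=\partial H-\mathrm{int}\,D$. Suppose that $F$ is cooriented out of $H$ and carries a germ of structure. Suppose also that near $\partial F$ this germ is identified with the threefold cover of the germ of a straight tube along $\partial\Delta\times\{0\}$, so that $F$ covers a collar of the boundary in $\Delta\times\{0\}$ and its positive side is $s>0$. We call $F$ a \emph{page}.

A \emph{layer} of type $(g,\epsilon)$ is a compact manifold $C$ with an unbranched structure, whose boundary consists of a bottom copy of $F$, a top copy of $F$, and an annulus. It lies on the positive side of the bottom and on the negative side of the top. The germ along the annulus is the threefold cover of $A(g)$, and $C$ lies on its inner side. Following the annulus from bottom to top gives a deck transformation $\epsilon\in\bZ/3$ of $\partial F$, the \emph{twist}.

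Near its annulus a layer looks like a neighborhood of a branch arc, and it will be used in place of one.

\begin{defn}
A \emph{stack} is a page $F\subset\partial H$ with layers $C_1,\dots,C_m$ such that:
\begin{itemize}
\item[(S1)] if the bottom of $C_j$ is glued to $F\subset H$, the identification of the top with $F$ extends to a homeomorphism $H\cup C_j\to H$;
\item[(S2)] the germ along $F$ extends to a formal structure on $H$;
\item[(S3)] on the space $X$ obtained from $H$ and the $C_j$ by identifying all the copies of $F$, the holonomy $\pi_1(X)\to G$ factors through a finitely generated free group.
\end{itemize}
\end{defn}

By induction, (S1) also holds for any pile $C_{j_1}\cup\dots\cup C_{j_n}$ of layers.

\begin{pro}\label{stack}
For any finite list $(g_j,\epsilon_j)$, $1\le j\le m$, for which the walls $A(g_j)$ are defined, there is a stack whose layers have these types.
\end{pro}

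The proof occupies the rest of this section.

\subsection{Twin branch arcs.}
Let $\Sigma$ be a compact cooriented surface with a germ of structure, and let $d_0$ be a disc in its interior. Let $Y_1,\dots,Y_m$ be compact connected manifolds, each with a bottom and a top copy of $\Sigma$ in its boundary. Suppose that they carry formal structures which are genuine near the boundary and have the given germ along both copies. \emph{Closing up} $Y_j$ means gluing its top to its bottom. Suppose that $Y_j$ contains a cylinder $d_0\times[0,1]$ between the two copies of $d_0$, which closes up to a solid torus with trivial holonomy.

\begin{lem}\label{twin}
After a change of the germ along $\Sigma$ inside $d_0$, each $Y_j$ has a branched structure, with the same flat bundle and otherwise the same boundary germ, such that:
\begin{enumerate}
\item the branch locus consists of two arcs, homotopic with fixed ends to $\{x\}\times[0,1]$ and $\{x'\}\times[0,1]$, where $x,x'\in d_0$;
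\item the closed up arcs have neighborhoods which, together with the cooriented meridian discs cut out by $\Sigma$, are isomorphic to $(V,d)$ and $(V,-d)$.
\end{enumerate}
Here $V$ is a branched solid torus with trivial holonomy. The pair $(V,d)$, and the two isomorphisms near $\Sigma$, are independent of $j$.
\end{lem}

\begin{proof}
Cut a neighborhood of a standard circle along a meridian disc. Place one copy of the resulting branched cylinder along $\{x\}\times[0,1]$, and another, upside down, along $\{x'\}\times[0,1]$. By (F1), after twisting the placements if necessary, we can deform the formal structure of $Y_j$ to agree with theirs. The deformation can be taken the same near all copies of $\Sigma$. Use (F3) to make it genuine again along the rest of $d_0$, in the same way on all copies. Now apply Lemma \ref{wrinkle} to the complements of the cylinders, and then Lemma \ref{common} to the $2m$ arcs in the disjoint union of the $Y_j$.
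\end{proof}

We call $(V,\pm d)$ a \emph{twin pair}.

\subsection{Branched layers.}
Let $H_0$ be a handlebody of genus $m$, with disjoint discs $D,d_0\subset\partial H_0$. Choose loops $a_1,\dots,a_m$ in $\partial H_0-d_0$, based at $D$, which form a basis of $\pi_1(H_0)$. Dragging $D$ around $a_j$ sweeps out a solid cylinder $U_j\subset\partial H_0\times[0,1]$. Let $Y_j$ be the closure of its complement.

Give the lateral boundary of $U_j$ the germ of the threefold cover of $A(g_j)$, with $Y_j$ on the inner side and with twist $\epsilon_j$. The core of this annulus is null, so the germ extends formally over $U_j$. We take the same extension over all copies of $D$. Define a flat bundle on $H_0$ by giving $a_j$ the holonomy dictated by this wall, and pull it back to $\partial H_0\times[0,1]$. Extend the formal structure from $D$ to $H_0$, which retracts to a graph, and make it genuine along $\partial H_0-\mathrm{int}\,D$ by (F3). By (F1), after a twist of $U_j$ if necessary, the product formal structure on $\partial H_0\times[0,1]$ can be deformed, relative to the top and bottom, to agree with the one on $U_j$.

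Lemma \ref{twin} now applies to the $Y_j$. They become layers of the required types, except that they are branched along one twin pair.

\subsection{Two auxiliary pieces.}\label{aux}
Let $p=1$ or $p=3$. Let $S_p$ be a surface as in Proposition \ref{product}, for walls which will be specified in \ref{glue}. Cap off its circles $s_i$ by discs to get $\hat S_p$, and put
$$
H_p=\hat S_p\times[-1,1].
$$
This is a handlebody. The flat bundle on $S_p\times\bR/\bZ$ is pulled back from $\hat S_p$, because the fibers and the $s_i$ have trivial holonomy.

Let $F_p$ be $\partial H_p$ minus the two copies of each cap. The structure on $S_p\times\bR$ gives a germ along $F_p$. The surface $F_p$ is the union of two annuli $\Sigma_1,\Sigma_2$, which are neighborhoods of $b_1\times[-1,1]$ and $b_2\times[-1,1]$, and two faces contained in $S_p\times\{\pm1\}$. On the product of a face with $[0,1]$ we pull back the structure by
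\begin{equation}\label{faces}
((x,\pm1),t)\longmapsto\big(x,\pm(1+pt)\big)\in S_p\times\bR/\bZ .
\end{equation}
The germs at $t=0$ and $t=1$ are both the given one.

It remains to fill the solid tori $\Sigma_i\times[0,1]$. The germ along their boundaries is now prescribed, and the flat bundle is pulled back from $\hat S_p$. A meridian consists of an arc across $\Sigma_i\times\{0\}$, the same arc in $\Sigma_i\times\{1\}$, and two vertical segments. In product coordinates the derivative of the developing map traces the same path in $\Fr$ along the two arcs. Along the two segments it traces loops homotopic to $p$ and $-p$ times one fixed loop. The total class in $\pi_1(\Fr)=\bZ/2$ is zero, so the germ extends formally. We apply Lemma \ref{twin} to each solid torus.

Thus $F_p\times[0,1]$ has a structure which is branched along two twin pairs. By Proposition \ref{product}(3), \emph{the structures on $\Sigma_i\times[0,1]$ can be chosen before $S_p$ is}. We choose them now. Together with the pair of the previous subsection we have five twin pairs, and they stay fixed.

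\subsection{Drilling.}
Let $(V,\pm d)$ be one of the five pairs. The following changes are made once in $V$, away from $\partial V$, and are then used in every copy of $V$.

Make the branch curve $K$ Legendrian. Choose a framing $\lambda$ of $K$ which is not null, and let $K'$ be a Legendrian knot isotopic in $V-K$ to the push-off along $\lambda$. Remove a thin neighborhood of $K$ bounded by the threefold cover of a fine wall, and a thin neighborhood of $K'$ bounded by a fine wall. What remains is
$$
V^\circ\cong Q\times S^1,
$$
where the circle factor is parallel to $\lambda$, and $Q$ is a pair of pants obtained from a disc isotopic to $d$ by removing two discs.

Let $\phi$ be a Dehn twist of $V^\circ$ along a vertical annulus between the two new boundary tori. It is the identity near $\partial V$. From now on we cut $V^\circ$ along $\phi(Q)$, which takes the place of $d$ in the top and bottom surfaces. This has two consequences.

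First, $\phi(Q)$ meets each new torus in a longitude of the removed solid torus. Its framing differs by one from the framing given by the annulus, so it is null by (F2). After an isotopy, this curve projects homeomorphically to a section $\sigma$ of the corresponding fine wall.

Second, $V^\circ$ cut along $\phi(Q)$ is homeomorphic, by $\phi^{-1}$, to $Q\times[0,1]$. So topologically we have only removed two solid cylinders from the cut open $V$, each running from a disc in the bottom to the same disc in the top.

\subsection{Gluing.}\label{glue}
Choose $S_3$ by applying Proposition \ref{product} to the five walls coming from the knots $K$, with their sections $\sigma$. Choose $S_1$ in the same way from the five knots $K'$.

Consider one of these ten walls, corresponding to a circle $s_i\subset\partial S_p$. Let $\tilde A$ be its $p$-fold cover in which $\sigma$ lifts to a closed curve, cut open along such a lift. By \eqref{faces}, the two annuli $s_i\times\{\pm1\}\times[0,1]$ are copies of $\tilde A$. The manifold lies on their inner side, and the directions from bottom to top are opposite in the two copies. The drilled twins $(V,d)$ and $(V,-d)$ supply two more copies of $\tilde A$. There the manifold lies on the outer side, and the two directions are again opposite. Glue each of the first two annuli to the one of the last two which has the same direction.

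For each $j$, let $C_j$ be the union of the drilled manifolds $Y_j$, $F_1\times[0,1]$ and $F_3\times[0,1]$, with these twenty gluings. It has an unbranched structure. Its top and bottom are copies of one surface $F$ with one germ, and by Lemma \ref{twin} these do not depend on $j$. The rest of its boundary is the threefold cover of $A(g_j)$.

The surface $F$ is obtained from $\partial H_0\sqcup\partial H_1\sqcup\partial H_3$ by removing $D$ and forty other discs, and gluing the forty circles in pairs. Extend the gluings over the discs. They turn $H_0\sqcup H_1\sqcup H_3$ into a connected handlebody $H$ with $\partial H=F\cup D$. So $C_j$ is a layer of type $(g_j,\epsilon_j)$.

\subsection{Proof of Proposition \ref{stack}.}
We check the three conditions.

(S1) Before the gluings, $H\cup C_j$ is $H_0\sqcup H_1\sqcup H_3$ with a collar attached and with disjoint solid cylinders removed from the collar. A cylinder may be knotted in the collar, but it is a ball which meets the outer boundary in a single disc. Removing such balls does not change the manifold. So there is a homeomorphism to $H_0\sqcup H_1\sqcup H_3$ which is the identity on the top surface and takes the side and floor of each cylinder to the corresponding disc. The gluings become gluings of discs, which agree on the boundary circles with those defining $H$. They are therefore isotopic to them relative to these circles, and (S1) follows.

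(S2) The handlebody $H$ is cut into balls by three kinds of discs: the twenty gluing discs, meridian discs of $H_0$, and discs $\alpha\times[-1,1]\subset H_p$ for arcs $\alpha\subset S_p$. We choose the last two kinds away from $D$ and from the discs $d_0$ in which the germs were changed. The boundaries of the first kind are null by the choice of $\lambda$. Those of the second kind are null because the germ came from a formal structure on $H_0$. Those of the third kind bound discs in the structure on $S_p\times\bR$. The curve $\partial D$ is null too. The germ thus extends formally over all these discs, and then over the balls by (F1).

(S3) Before the gluings, $X$ has three components. Their flat bundles are pulled back from $H_0$, $\hat S_1$ and $\hat S_3$, whose fundamental groups are free. The closed up annuli are tori which map trivially to these groups. For the drilled tori this follows from Lemma \ref{twin}(1), and for the others it holds because $s_i$ bounds a disc in $\hat S_p$. By van Kampen's theorem the holonomy factors through the free product of these three groups and the fundamental group of the gluing graph. \qed

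\section{CR structures associated to dense representations.}\label{sec:main}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $M$ be a closed connected oriented 3-manifold, and let $\rho:\pi_1(M)\to\PU$ have dense image. Then $\rho$ is the holonomy of a spherical CR structure on $M$, compatible with the orientation, if and only if it lifts to the double cover of $\PU$.
\end{thm}

By Lemma \ref{lift}, it follows from the next statement.

\begin{thm}\label{relative}
Let $M$ be compact and connected, with a formal structure which is genuine near $\partial M$ and whose holonomy $\rho$ has dense image. Then $M$ has a spherical CR structure with holonomy $\rho$ and with the same germ along $\partial M$.
\end{thm}

\subsection{A neck.}
Let $B_g$ be the threefold cover of the tube of $h_g$, branched along the axis. Its meridian is null. By (F3) we can attach a 2-handle to $B_{\tau_1}$ and get a branched structure on $S^2\times[0,1]$, in which $B_{\tau_1}$ is the product of a disc with $[0,1]$. Let $f$ be the developing map. For $g$ near $\tau_1$ the map
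$$
(x,s)\longmapsto\exp\big(\chi(s)\log(g\tau_{-1})\big)f(x,s)
$$
defines a branched structure $N_g$ on $S^2\times[0,1]$ which contains $B_g$. The germs along its two boundary spheres do not depend on $g$.

\subsection{The choice of the stack.}
Choose a small $\eta\le\eta_0$ and a small symmetric open neighborhood $\cO\subset\cO_0$ of $1$. Let $\cK$ be the closure of the set of all $e\,h(0)^{-1}h(1)\,e'$, where $e,e'\in\cO$ and $h$ is $\eta$-straight. We require that $\cK$ be compact and that $A(g)$ be defined for $g$ near $\cK$. We also require that, for $g\in\cO\tau_1\cO^2$, the neck $N_g$ exist and $h_g$ be $\eta_0$-straight. By compactness there is a finite list $(g_j,\epsilon_j)$ in $\cK\times\bZ/3$ such that
\begin{equation}\label{net}
\text{for all }(v,\epsilon)\in\cK\times\bZ/3\text{ there is }j\text{ with }g_j\in v\cO\cap\cO v\text{ and }\epsilon_j=\epsilon .
\end{equation}
This property persists under small changes of the $g_j$.

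Take a stack with these types. By (S3) its holonomy factors as $\pi_1(X)\to\Phi\to G$, with $\Phi$ free. Since $\rho$ has dense image, the second map can be approximated by $\rho\circ\iota$, for a homomorphism $\iota:\Phi\to\pi_1(M)$. This is the only use of density. Apply the deformation principle first along $F$, keeping the germ near $\partial F$, and then on each layer. Along the annulus of $C_j$ we prescribe the threefold cover of $A(g_j')$, where $g_j'$ is the element near $g_j$ given by the new holonomy. We obtain a stack which still satisfies \eqref{net}, and whose holonomy is given by $\rho\circ\iota$. We drop the primes.

Embed $H$ in the interior of $M$ as a neighborhood of a graph, so as to induce the homomorphism $\pi_1(H)\to\Phi\to\pi_1(M)$. The flat bundle of $M$ restricts to that of $H$. By (F1), after twisting the 1-handles of $H$ and deforming the formal structure of $M$, this formal structure restricts to the one in (S2). Put $M'=M-\mathrm{int}\,H$. It is connected, and $\pi_1(M')\to\pi_1(M)$ is onto.

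\subsection{A structure with one branch arc.}
Let $L$ be given by Lemma \ref{thin}(2). Let $\Theta$ be the threefold cover of the straight tube $\delta_2\Delta\times\bR$, branched along the axis. Recall that the germ of the page near $\partial F$ is identified with a germ in $\Theta$. For small $\nu>0$, attach to the negative collar $F\times[-\nu,0]$ the part of $\Theta$ lying over the cup
$$
\big((\delta_2\Delta-\mathrm{int}\,\Delta)\times[-\nu,\tfrac14]\big)\ \cup\ \big(\delta_2\Delta\times[\tfrac14,2L+1]\big).
$$
The result $Z_-$ is homeomorphic to $\partial H\times[0,1]$. One of its boundary components consists of $F$, the annulus over $\partial\Delta\times[0,1/4]$, and the branched disc over $\Delta\times\{1/4\}$. Define $Z_+$ in the same way from the positive collar of $F$, with $s$ replaced by $-s$.

Glue the far end discs of the two tubes to the two end discs of $B_g\subset N_g$. The union $Z_-\cup N_g\cup Z_+$ has four boundary components. Two of them contain the copies of $F$, and the branch arc runs from one of these to the other. Call the remaining two $R_-$ and $R_+$. Their germs are unbranched and independent of $g$.

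Cut along the middle sphere of $N_g$ and cap both sides formally by balls. Each half becomes a product $\partial H\times[0,1]$, with a formal structure extending the germ along $F$. By (F1), the formal structures along $R_\pm$ are therefore homotopic to the one along $\partial H\subset M$. So the germ along $R_-$ extends formally over $H$, and the germ along $R_+$ extends formally over $M'$, relative to $\partial M$. By Lemma \ref{wrinkle} we get a branched structure on
$$
W_g=H\cup Z_-\cup N_g\cup Z_+\cup M'.
$$
The middle sphere divides $W_g$ into a copy of $H$ minus a ball and a copy of $M'$ minus a ball.

Using Lemma \ref{join}, join the standard circles on each side to the branch arc on the same side. We do this away from $N_g$ and from the parts of the tubes with $|s|\le L$ or $|s|\ge L+1$. Then make the arc Legendrian on each side. The branch locus of $W_g$ is now a single arc $k$, which crosses the middle sphere once. None of these choices depends on $g$.

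\subsection{Removing the arc.}
Lemma \ref{thin}(2) gives $\eta$-straight paths $h_-$ and $h_+$ whose branched tubes are neighborhoods of the two parts of $k$ outside $N_g$. (To apply it, restore the missing quarter unit of tube at each end of $k$.) Let $h:[0,n]\to G$ be the concatenation of $h_-$, $h_g$ and $h_+$, with $h_g$ occupying $[l,l+1]$. Put $u_i=h(i-1)^{-1}h(i)$. Only $u_{l+1}=g$ depends on $g$.

Set $e_0=e_n=1$. Using \eqref{net}, choose $e_1,\dots,e_l\in\cO$ in increasing order, and $e_{n-1},\dots,e_{l+1}\in\cO$ in decreasing order, so that
$$
e_{i-1}^{-1}u_ie_i=g_{j_i}\qquad(i\ne l+1)
$$
for some indices $j_i$. For the remaining index choose any layer with $g_{j_{l+1}}\in\tau_1\cO$, and set
$$
g=e_l\,g_{j_{l+1}}\,e_{l+1}^{-1}\in\cO\tau_1\cO^2 .
$$
The same equation then holds for $i=l+1$. By Lemma \ref{shadow}, the threefold cover of $A(g_{j_1},\dots,g_{j_n})$ embeds in $W_g$. It runs from one copy of $\partial F$ to the other and encloses a tubular neighborhood of $k$. Following it from one end to the other gives a deck transformation of $\partial F$, which does not depend on $g$. By \eqref{net} the twist of the layer $j_{l+1}$ is at our disposal. We choose it so that $\sum_i\epsilon_{j_i}$ is this deck transformation.

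Remove the enclosed neighborhood of $k$. The remaining manifold $W$ is unbranched. Apart from $\partial M$, its boundary consists of the two copies of $F$ and the embedded annulus. This is exactly the boundary germ of the pile
$$
C=C_{j_1}\cup\dots\cup C_{j_n},
$$
and $W$ and $C$ lie on opposite sides of it. Hence $W\cup C$ has an unbranched structure.

\subsection{The topology and the holonomy.}
What is left of the middle sphere is a disc, which cuts $W$ into two parts $W_-$ and $W_+$. They are obtained from $H$ and $M'$ by removing a ball together with a neighborhood of an arc from that ball to the boundary. Each removed set is a ball which meets the boundary in a disc disjoint from $F$. So there are homeomorphisms $W_-\to H$ and $W_+\to M'$ which are homotopic to the inclusions and are the identity on $F$ and near $\partial M$.

The pile $C$ is glued to $W_-$ along its bottom and an adjacent annulus. The extra annulus does not affect the result. By (S1), $W_-\cup C$ is homeomorphic to $H$ by a map which is the identity on the top copy of $F$. Thus $W\cup C$ is obtained by gluing $H$ to $M'$ along a homeomorphism of $\partial H$ which is the identity outside the disc $D$. Such a homeomorphism is isotopic to the identity, so $W\cup C\cong M$.

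The flat bundle over $W_+$ is the original one. Since $\pi_1(M')\to\pi_1(M)$ is onto, the holonomy is $\rho$. Nothing was changed near $\partial M$. This proves Theorems \ref{relative} and \ref{main}. \qed

\subsection{Consequences.}
The lifting condition does not involve the orientation. Proposition \ref{eight} therefore gives the following.

\begin{cor}\label{fillings}
All but finitely many Dehn fillings of the figure eight knot complement carry spherical CR structures, with either orientation.
\end{cor}

The group $G$ has dense subgroups with two generators \cite{Ku}, and representations of free groups always lift. This gives a purely topological sufficient condition.

\begin{cor}\label{free}
A closed oriented 3-manifold whose fundamental group maps onto a free group of rank two carries a spherical CR structure.
\end{cor}

For instance, this applies to the connected sum of any closed oriented 3-manifold with two copies of $S^2\times S^1$.

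\subsection{Flat conformal structures.}

\begin{thm}\label{conformal}
Theorems \ref{main} and \ref{relative} and Corollary \ref{free} hold for flat conformal structures, with $\mathbf{SO}_0(4,1)$ and its spin double cover in place of $G$ and $\tilde G$.
\end{thm}

\begin{proof}
Write $S^3=\bR^3\cup\{\infty\}$, and let $\tau_s$ and $\delta_r$ be the Euclidean translations along an axis and the dilations. The real plane is replaced by the hyperbolic plane bounded by this axis, and the complement of its boundary circle is equivariantly $\mathbf H^2\times S^1$. The group is transitive on all nonzero tangent vectors, with connected stabilizer, so the word Legendrian can be dropped. Only two arguments need to be changed.

In Lemma \ref{fill}, a Fuchsian group is now centralized by the rotations about its circle. Take $T$ of genus two, and $P$ of genus four. Conjugate the holonomy of one handle of $T$ by a small rotation which commutes with the holonomy of the boundary of that handle and moves the circle. By the deformation principle this changes the structure over $T$ relative to $\partial T$. The centralizer in the Lie algebra is now zero, so the product of two commutators is a submersion and the proof goes through.

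In Proposition \ref{product} we need blocks of both signs. The block of Lemma \ref{fill} now has Euler number zero relative to the section $\{x\}\times\bR/n\bZ$ of the wall, since this is so before the deformations. Apply Lemma \ref{thin}(1) to a round circle in $S^3$, choosing the path $u$ so that this section has linking number $\pm1$ with the circle. Glue the complementary solid torus to the outer side of the wall. It fibers over a disc, with a section of linking number zero. We obtain blocks of Euler numbers $1$ and $-1$, which replace the blocks of Euler numbers $2$ and $-1$.
\end{proof}

\section{Appendix}

We prove the three lemmas on branched structures.

\subsection{Proof of Lemma \ref{wrinkle}.}
By (F3) we may assume that the formal structure is genuine near the 2-skeleton of a triangulation. Over a 3-simplex the flat bundle is trivial. We use the wrinkling theorem of Eliashberg and Mishachev \cite{EM1} in the following form.

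\emph{Let $B$ be a compact 3-manifold, and let $TB\to TS^3$ be a fiberwise isomorphism which covers a map $f$ and equals $df$ near $\partial B$. Then there is a map $B\to S^3$, equal to $f$ near $\partial B$, which is a local diffeomorphism outside finitely many disjoint balls. Near each ball it is equivalent, by changes of coordinates in the source and target, to the germ along the unit ball $B^3$ of}
$$
w(y,z)=\big(y,\ z^3+3(|y|^2-1)z\big),\qquad y\in\bR^2,\ z\in\bR .
$$

The complement of the balls is connected, so the map preserves orientation there. The equator of $B^3$ is mapped to an unknot $c$, and the two hemispheres are mapped to discs spanning $c$ which bound a lens. On the complement of $\mathrm{int}\,B^3$, the map $w$ is injective except over this lens, where it has two sheets that differ by one turn around $c$. So this restriction lifts to an embedding into the threefold cyclic cover of $S^3$ branched over $c$. That cover is a 3-sphere. The image of $\partial B^3$ is a tame sphere, and it bounds a ball on its other side. Replace $B^3$ by this ball. The only branching it introduces is one standard circle. \qed

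\subsection{Bubbling.}
Let $e$ be an embedded disc which misses the branch locus and develops injectively. Cut the manifold along $e$, and glue in cyclically two copies of $S^3$ slit along $\dev(e)$. Topologically this is a connected sum with $S^3$, performed inside a ball around $e$. It makes $\partial e$ a standard circle. We call it \emph{bubbling} along $e$.

\subsection{Proof of Lemma \ref{join}.}
Let $q$ be a real polynomial with $q'(z)=(z^2-1)^2$. In suitable coordinates in the source and target, the developing map near the connecting arc is
$$
(z,t)\longmapsto(q(z),t)
$$
near $[-1,1]\times\{0\}\subset\bC\times\bR$. Bubble along the rectangle $[-1+\nu,1-\nu]\times[-2\varepsilon,2\varepsilon]$, with its corners rounded.

Let $D$ be a small disc centered at $q(-1)$, and take $\nu$ so small that $q(-1+\nu)$ lies in its interior. Over $D\times[-\varepsilon,\varepsilon]$ there is then a five-sheeted cover, branched over two vertical segments with monodromies $a=(123)$ and $b=(345)$. It is a product of a disc and an interval. Since
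$$
ababa=(14)(25)=babab,
$$
the fifth power of the generator of the braid group on two strands fixes the pair $(a,b)$. We can therefore replace this cover by the one branched over the braid with five half twists. The new cover is again a ball, with the same boundary, and the two strands are interchanged.

Do the same near $q(1)$. The two lower ends of the original arcs are now connected through the top side of the rectangle, and the two upper ends through its bottom side. There is no closed component. \qed

\subsection{Proof of Lemma \ref{common}.}
It suffices to remove one standard circle $c$ while preserving the hypotheses. Say that $c$ lies in the component of $k_1$. Choose a connecting arc $\gamma$ from $k_1$ to $c$ whose development meets $\dev(c)$ only at its end. Divide it into three arcs $\gamma_0,\gamma_1,\gamma_2$, where $\gamma_0\cup\gamma_1$ is so short that the given isomorphisms copy it next to every $k_i$. Take a thin disc $e$ with diameter $\gamma_1$, and bubble along all the copies of $e$.

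For $i\neq1$, consider one of the two new sheets $S^3-\dev(e)$. It contains a copy of $\dev(\gamma_2)$ and of the unknot $\dev(c)$. The set $\dev(e\cup\gamma_2)$ can be shrunk towards its endpoint on the unknot, so the unknot bounds a disc which meets this set only at that point. Bubble along this disc. Now every $k_i$ is followed by an arc $\gamma_0$, a standard circle $\partial e$, an arc $\gamma_2$ and a standard circle $c$, and the developments of these curves do not depend on $i$.

The germs along $\partial e\cup\gamma_2\cup c$ are isomorphic for all $i$. Indeed, the germ along a standard circle is determined by its development, and a deck transformation matches the sheets in which $\gamma_2$ arrives. Join along $\gamma_2$ inside this common germ. We obtain null-homotopic branch circles $c_i$ with the same development and with isomorphic germs.

In the same way, using a deck transformation along $c_i$, the given isomorphisms extend to the germs along $k_i\cup\gamma_0\cup c_i$. Join along $\gamma_0$ inside this common germ. The new arcs have isomorphic germs, and the isomorphisms are unchanged near the ends. The new arcs are homotopic to the old ones because the $c_i$ are null-homotopic. The number of standard circles has decreased by one. \qed

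\end{document}
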